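\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\inte}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The annulus theorem on sub-Riemannian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sullivan's annulus theorem for quasiconformal and bilipschitz mappings of the sub-Riemannian sphere $\Sp^{2n+1}$, for every $n$. The main step is a deformation theorem in the Heisenberg group: an embedding that moves points only a little can be cut off to a global homeomorphism, with a polynomial loss in the dilatation. Neither smoothness nor small dilatation is assumed. Locally, the cut-off is a product of boundedly many smooth conjugates of the embedding and of its inverse. No hyperbolic manifolds or torus trick are used, and in Euclidean space the argument is an elementary proof of Sullivan's deformation theorem.

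As an application, every branched quasiregular self-mapping of the sub-Riemannian sphere becomes uniformly quasiregular after composition with a quasiconformal homeomorphism. This settles a problem left open by F\"assler, Lukyanenko and Peltonen. We also show that the quasi-isometry group of complex hyperbolic space has a simple subgroup of index at most two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The infinitesimal distortion of a mapping $f$ between metric spaces is measured by
\[
H(x,f)=\limsup_{r\to0}\frac{\sup\{d(fx,fy): d(x,y)\le r\}}{\inf\{d(fx,fy): d(x,y)=r\}} .
\]
An embedding of an open set is \emph{$K$-quasiconformal} if $H(\cdot,f)$ is locally bounded and is at most $K$ almost everywhere. Allowing $f$ to branch leads to \emph{quasiregular} mappings. This paper is about gluing such mappings on contact manifolds equipped with a Carnot--Carath\'eodory distance. The model spaces are the Heisenberg group $\He=\He^n$ and its conformal compactification, the sphere $\Sp=\Sp^{2n+1}\subset\C^{n+1}$, where $n\ge1$.

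In Euclidean space, the tools for gluing are Sullivan's deformation and annulus theorems \cite{Su}, worked out in detail by Tukia and V\"ais\"al\"a \cite{TV}. They are the quasiconformal and bilipschitz versions of topological results of \v Cernavski\u\i, Edwards and Kirby \cite{Ce,EK}, and their proofs rest on the existence of almost parallelizable closed hyperbolic manifolds.

These theorems do not apply in $\He$, where a quasiconformal mapping has to respect the horizontal distribution. The substitute has been the flow method of Kor\'anyi and Reimann \cite{KR}, in which one cuts off the potential of a contact vector field. It is limited to mappings that are already known to come from a flow. Balogh, F\"assler and Peltonen \cite{BFP}, and then F\"assler, Lukyanenko and Peltonen \cite{FLP}, used it to turn explicit winding maps into uniformly quasiregular ones. In \cite[\S4]{FLP}, the lack of an annulus theorem is identified as the obstacle to treating general quasiregular mappings. We remove this obstacle in all dimensions.

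\begin{defi}
A \emph{round ball} in $\Sp$ is the image of a closed Kor\'anyi ball under a conformal transformation. A \emph{standard ball} in a contact manifold is the image of a closed Kor\'anyi ball under a smooth contact embedding of one of its neighborhoods.

A quasiconformal mapping between cooriented contact manifolds is \emph{positive at $x$} if its Pansu differential at $x$ exists, is invertible and preserves the coorientation. It is \emph{positive} if this holds almost everywhere.
\end{defi}

For even $n$, positive means sense-preserving. Our first result is the following.

\begin{thm}[Annulus theorem]\label{t:annulus}
Let $E_1,\dots,E_k\subset\Sp$ be disjoint round balls, and let $f$ be a positive quasiconformal embedding of a neighborhood of $\bigcup\partial E_i$ into $\Sp$. Let $X_i$ be the component of $\Sp\setminus f(\partial E_i)$ into which $f$ maps the inner side of $\partial E_i$. If the closures of the $X_i$ are disjoint, then $f$ agrees near $\bigcup\partial E_i$ with a quasiconformal homeomorphism of $\Sp$. If $f$ is locally bilipschitz, this homeomorphism can be chosen bilipschitz.
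\end{thm}

The case $k=1$ is a Schoenflies theorem, and the case $k=2$ is the annulus theorem proper. For mappings defined on whole balls, the ambient manifold can be arbitrary.

\begin{thm}\label{t:balls}
Let $E_1,\dots,E_k$ be disjoint standard balls in a connected cooriented contact sub-Riemannian manifold $M$. Let $f$ be a quasiconformal embedding of a neighborhood of $\bigcup E_i$ into $M$ that is positive at some interior point of each $E_i$. Then $f$ agrees near $\bigcup E_i$ with a compactly supported quasiconformal homeomorphism of $M$. If $f$ is locally bilipschitz, this homeomorphism can be chosen bilipschitz.
\end{thm}

A version with control of the dilatation is given in Theorem \ref{t:quant}. All of these results come from the next theorem. We write $B(A,r)$ for the open $r$-neighborhood of a set $A$, and $\|h\|=\sup d(h(x),x)$ for the displacement of a mapping $h$ on its domain.

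\begin{thm}[Deformation theorem]\label{t:def}
There are constants $\varepsilon>0$ and $C\ge1$, depending only on $n$, with the following property. Let $A\subset\He$ be any nonempty set, and let $r>0$. To each topological embedding $h:B(A,r)\to\He$ with $\|h\|\le\varepsilon r$ one can assign a homeomorphism $\hat h$ of $\He$ so that:
\begin{enumerate}
\item $\hat h=h$ near $A$, $\hat h=\id$ outside $B(A,r)$, and $\|\hat h\|\le C\|h\|$;
\item if $h$ is the identity on $B(x,r)\cap B(A,r)$, then $\hat h(x)=x$;
\item if $h$ is $K$-quasiconformal, then $\hat h$ is $CK^C$-quasiconformal, and if $h$ is locally $L$-bilipschitz, then $\hat h$ is $CL^C$-bilipschitz;
\item $\hat h$ depends continuously on $h$ with respect to locally uniform convergence.
\end{enumerate}
\end{thm}

Note that $\varepsilon$ does not depend on $K$. The same proof works in $\R^m$ (Remark \ref{r:eucl}).

We then return to the problem from \cite{FLP}. A quasiregular self-mapping is \emph{uniformly quasiregular} (UQR) if one bound on the dilatation holds for all of its iterates. Its \emph{Julia set} is the set of points near which the iterates do not form a normal family.

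\begin{thm}\label{t:uqr}
Let $f:\Sp\to\Sp$ be a quasiregular mapping that is neither constant nor injective. Then there is a quasiconformal homeomorphism $\varphi$ of $\Sp$ such that $f\circ\varphi$ and $\varphi\circ f$ are UQR and their Julia sets are Cantor sets. In particular, the branch set of $f$ is the branch set of a UQR mapping.
\end{thm}

For Riemannian spheres, this is due to Martin \cite{Ma} and Martin--Peltonen \cite{MP}, building on the conformal traps of Iwaniec and Martin \cite{IM}. Corollary \ref{c:lens} covers lens spaces. Our last application concerns groups of mappings; the Euclidean counterparts are in \cite{Su} and \cite{Gi}.

\begin{thm}\label{t:group}
\leavevmode
\begin{enumerate}
\item The groups of quasiconformal and of bilipschitz homeomorphisms of a closed contact sub-Riemannian manifold are locally contractible in the uniform topology.
\item The quasiconformal group of $\Sp^{2n+1}$, and hence the quasi-isometry group of complex hyperbolic $(n+1)$-space, has a simple subgroup of index at most two.
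\end{enumerate}
\end{thm}

The proof of Theorem \ref{t:def} starts from an observation of Sullivan: a homeomorphism of a domain that moves each point by a small fraction of its distance to the boundary extends by the identity. To build one, we place a suitably shrunken copy of $h$ on each Whitney ball of the domain. The difficulty is to join neighboring copies, since $h$ itself cannot be cut off. We cut off only the \emph{conjugating maps}, which are smooth, in many short steps, and we combine the resulting conjugates of $h$ in an alternating product that telescopes.

Conjugating a nearly identical homeomorphism by a cut-off smooth map is the idea behind Edwards' wrapping construction (see \cite{Si}). Our alternating products play the role that immersions play in the torus trick, and they are in the spirit of holonomic approximation \cite{EM}. The Schoenflies step is Mazur's swindle \cite{Mz}, which Gehring \cite{Ge} adapted to Euclidean quasiconformal mappings.

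Section \ref{s:prelim} collects background. We construct the alternating products in \S\ref{s:words} and prove Theorem \ref{t:def} in \S\ref{s:def}. Theorems \ref{t:annulus} and \ref{t:balls} are proved in \S\ref{s:annulus}, Theorem \ref{t:uqr} in \S\ref{s:uqr}, and Theorem \ref{t:group} in \S\ref{s:group}.

\section{Quasiconformal mappings on contact manifolds}\label{s:prelim}

\subsection{The Heisenberg group and the sphere}
We take $\He=\C^n\times\R$ with group law and contact form
\[
(z,t)(z',t')=(z+z',\,t+t'+2\operatorname{Im} z\cdot\bar z'),\qquad
\alpha=dt+2\sum_j(x_j\,dy_j-y_j\,dx_j).
\]
The Carnot--Carath\'eodory distance $d$ is geodesic and left-invariant, and it scales under the dilations $\delta_r(z,t)=(rz,r^2t)$. By a \emph{similarity} we mean a map
\[
\Phi_{a,r}(y)=a\cdot\delta_r(y),\qquad a\in\He,\ r>0 .
\]
Similarities are affine maps of $\R^{2n+1}$. The Kor\'anyi norm $|(z,t)|=(|z|^4+t^2)^{1/4}$ is comparable to the distance from the origin. We put $D_r=\{|x|\le r\}$, and we reserve $B(x,r)$ for open balls of $d$.

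The Cayley transform identifies $\Sp$ conformally with $\He\cup\{\infty\}$. The conformal transformations of $\Sp$ include the similarities, the isometry $\kappa(z,t)=(\bar z,-t)$, which reverses the coorientation, and the Kor\'anyi inversion $\iota$, which satisfies $|\iota(x)|=1/|x|$. In particular, the closure of the complement of a round ball is a round ball.

By Darboux's theorem, a contact sub-Riemannian manifold is covered by smooth contact charts with values in $\He$. These charts are locally bilipschitz.

\subsection{Dilatation}
Write $K(f)$ for the essential supremum of $H(\cdot,f)$. We use the following standard facts \cite{KR,MM,HK}.

\begin{enumerate}
\item[(Q1)] A quasiconformal mapping preserves null sets and has an invertible Pansu differential almost everywhere. In charts, this differential has the form $(z,t)\mapsto(Sz,\lambda t)$, where $S$ multiplies the symplectic form by $\lambda$. Positivity means $\lambda>0$. Inverses and compositions are quasiconformal, with $K(f^{-1})=K(f)$ and $K(f\circ g)\le K(f)K(g)$.
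\item[(Q2)] A $K$-quasiconformal mapping between open subsets of $\He$ is locally quasisymmetric, quantitatively. Consequently, $H(x,f)\le H_0(n,K)$ at \emph{every} point. Moreover, for $a>1$, every sequence of $K$-quasiconformal embeddings $f_j:\inte D_a\to\He$ with $f_j(0)=0$ and $\max_{D_1}|f_j|=1$ has a subsequence that converges locally uniformly to an embedding.
\end{enumerate}

The next lemma is the only removability statement that we need.

\begin{lemma}\label{l:rbl}
Let $g:U\to U'$ be a homeomorphism between open subsets of $\He$, and let $\Omega\subset U$ be open. Suppose that there is $c\ge1$ such that, for each $x\in U\setminus\Omega$,
\[
c^{-1}d(x,y)\le d(gx,gy)\le c\,d(x,y)\quad\text{for all $y$ near $x$}.
\]
If $g$ is $K$-quasiconformal on $\Omega$, then it is $\max(K,c^2)$-quasiconformal on $U$. If $g$ is locally $L$-bilipschitz on $\Omega$, then it distorts the lengths of curves in $U$ by a factor of at most $\max(L,c)$.
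\end{lemma}

\begin{proof}
In the first case, $H(\cdot,g)\le H_0$ on $\Omega$ by (Q2), and $H(\cdot,g)\le c^2$ elsewhere. In the second case, the pointwise Lipschitz constants of $g$ and $g^{-1}$ are at most $\max(L,c)$ at every point.
\end{proof}

\subsection{Contact flows}
Contactomorphisms are always smooth in this paper. By Libermann's theorem (see \cite[\S2.3]{Gei}), a smooth function $P$ determines a unique contact vector field $V_P$ with \emph{potential} $\alpha(V_P)=P$, and every contact vector field arises in this way. The field $V_P$ depends linearly and locally on $P$. So a contact flow can be cut off by multiplying its potential by a bump function. This operation commutes with similarities, since they multiply $\alpha$ by constants.

\begin{lemma}\label{l:smooth}
Let $M$ be a connected cooriented contact manifold. Each of the following can be achieved by a compactly supported contactomorphism that preserves the coorientation.
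\begin{enumerate}
\item Any $k$ distinct points can be moved to any $k$ distinct points.
\item A positive Pansu differential $(z,t)\mapsto(Sz,\lambda t)$ can be realized near the origin of a Darboux chart, with support in the chart.
\item A standard ball $E$ can be mapped into any neighborhood of any of its interior points, with support in any given neighborhood of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every tangent vector is a value of a contact vector field with arbitrarily small support. So the orbits of the group generated by the flows of such fields are open. This also holds in the complement of a finite set, which is connected, and (1) follows.

The maps in (2) form the connected group $\R_+\times \mathrm{Sp}(2n,\R)$. Join the given map to the identity within this group, and cut off the resulting flow away from the origin.

For (3), identify $E$ with $D_1$. Cut off the flow $\delta_s$, $s\le1$, outside $D_1$, and follow it by a map from (1), supported in $\inte E$, that takes the origin to the given point.
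\end{proof}

\section{Alternating products of conjugates}\label{s:words}

For an embedding $h$ and a contactomorphism $p$, we write $h^p=p^{-1}\circ h\circ p$ wherever this is defined. We first explain the construction in the simplest case.

\begin{example}\label{ex:one}
Let $p_s$, $s\in[0,1]$, be a path of contactomorphisms, for instance $p_s=\delta_{1+s}$, and let $\chi$ be a bump function. We want a mapping that equals $h^{p_0}$ well inside $\{\chi=0\}$ and $h^{p_1}$ well inside $\{\chi=1\}$.

If $p_1$ were very close to $p_0$, we could cut off the flow to get a contactomorphism $q$ interpolating between them, and use $h^q$. For a long path this fails, because the flow carries points across the region where $\chi$ varies. So we divide $[0,1]$ into $m$ short intervals, let $q_i$ interpolate between $p_{(i-1)/m}$ and $p_{i/m}$, and form
\[
h^{q_1}\,(h^{p_{1/m}})^{-1}\,h^{q_2}\,(h^{p_{2/m}})^{-1}\cdots(h^{p_{(m-1)/m}})^{-1}\,h^{q_m}.
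\]
Once $m$ is fixed, every factor is close to the identity if $h$ is close enough to the identity. So all factors are evaluated at nearly the same point. Where $\chi=0$ the product telescopes to $h^{p_0}$, and where $\chi=1$ it telescopes to $h^{p_1}$.
\end{example}

We need to do this for several bump functions at once, with uniform bounds. It is convenient to record the cancellations formally, before substituting $h$.

\subsection{Letters and words}
Let $I=[0,1]$. A \emph{$k$-letter} is a smooth map $p:\He\times I^k\to\He$ such that $p_\tau=p(\cdot,\tau)$ is a contactomorphism of $\He$ for each $\tau\in I^k$. A \emph{$k$-word} is a string
\[
w=[p_1]^{e_1}\cdots[p_\ell]^{e_\ell},\qquad e_j=\pm1,
\]
of $k$-letters. Words are multiplied by concatenation and inverted formally. An operation on letters is applied to a word letter by letter.

Two words are \emph{equivalent on} a set $X\subset\He\times I^k$ if, after restricting all letters to $X$, they represent the same element of the free group on the set of maps $X\to\He$.

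A $0$-letter is a single contactomorphism. For a $0$-word $w$ as above, we put
\[
w(h)=(h^{e_1})^{p_1}\circ\cdots\circ(h^{e_\ell})^{p_\ell}.
\]

\subsection{Cutting off one parameter}
Fix $\chi\in C_c^\infty(\He)$ and an integer $m\ge1$. Let $p$ be a $k$-letter with $k\ge1$, and write its parameter as $(s,\tau)\in I\times I^{k-1}$. We define $(k-1)$-letters $\sE_ip$, for $0\le i\le m$, and $\sC_ip$, for $1\le i\le m$. The first is the evaluation
\[
(\sE_ip)_\tau=p_{i/m,\tau}.
\]
For the second, note that $V_{s,\tau}=(Dp_{s,\tau})^{-1}\partial_sp_{s,\tau}$ is a contact vector field. Let $\widetilde V_{s,\tau}$ be the contact vector field with potential $\chi\,\alpha(V_{s,\tau})$; it has compact support. Given $x\in\He$, solve
\begin{equation}\label{e:ode}
\dot y(s)=-\widetilde V_{s,\tau}(y(s)),\qquad y(\tfrac im)=x,\qquad \tfrac{i-1}m\le s\le\tfrac im,
\end{equation}
and set
\[
(\sC_ip)_\tau(x)=p_{(i-1)/m,\tau}\big(y(\tfrac{i-1}m)\big).
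\]
We call this cut \emph{$\beta$-short} if $d(y(s),x)<\beta$ for all $x$, $s$ and $\tau$.

\begin{lemma}\label{l:cut}
Let $B'=B(0,\varrho)$ and $B=B(0,\varrho+\beta)$, and suppose that the cuts below are $\beta$-short.
\begin{enumerate}
\item If $\chi=0$ on $B$, then $\sC_ip=\sE_{i-1}p$ on $B'\times I^{k-1}$. If $\chi=1$ on $B$, then $\sC_ip=\sE_ip$ on $B'\times I^{k-1}$.
\item Let $Q\subset I^{k-1}$. If $\chi=\chi'$ on $B$ and $p=p'$ on $B\times I\times Q$, then the $i$-th cut of $p$ by $\chi$ and the $i$-th cut of $p'$ by $\chi'$ agree on $B'\times Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in B'$, the curve \eqref{e:ode} stays in $B$. If $\chi=0$ on $B$, the curve is constant. If $\chi=1$ on $B$, then $\dot y=-V_{s,\tau}(y)$, so $p_{s,\tau}(y(s))$ does not depend on $s$. This proves (1). In (2), the two differential equations coincide in $B$ for every $\tau\in Q$.
\end{proof}

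For a $k$-word $w$, define the $(k-1)$-word
\[
\sR^\chi_mw=(\sC_1w)(\sE_1w)^{-1}(\sC_2w)\cdots(\sE_{m-1}w)^{-1}(\sC_mw).
\]
Suppose that all cuts in this word are $\beta$-short. By Lemma \ref{l:cut}(1), the product telescopes: on $B'\times I^{k-1}$,
\begin{equation}\label{e:tel}
\sR^\chi_mw\ \text{ is equivalent to }\
\begin{cases}
\sE_0w&\text{if $\chi=0$ on $B$},\\
\sE_mw&\text{if $\chi=1$ on $B$}.
\end{cases}
\end{equation}

\subsection{Cutting off several parameters}
Fix $N\ge1$. A \emph{datum} is a pair $(p,\chi)$, where $p$ is an $N$-letter and $\chi=(\chi_1,\dots,\chi_N):\He\to I^N$ is smooth and compactly supported. Given integers $m_1,\dots,m_N\ge 1$, define the $0$-word
\[
W(p,\chi)=\sR^{\chi_N}_{m_N}\cdots\sR^{\chi_1}_{m_1}[p].
\]
Its length is $\ell=\prod_c(2m_c-1)$, and its exponents add up to $1$.

The construction is equivariant. If $\Phi$ and $\Psi$ are similarities, then
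\begin{equation}\label{e:equiv}
W(\Psi\circ p\circ\Phi,\ \chi\circ\Phi)\ \text{ is }\ W(p,\chi)\ \text{ with each letter $q$ replaced by }\Psi\circ q\circ\Phi .
\end{equation}
Indeed, $\Psi$ does not affect the fields $V_{s,\tau}$, and $\Phi$ pulls back both $V_{s,\tau}$ and $\widetilde V_{s,\tau}$.

The key property of $W(p,\chi)$ is that, locally, it depends only on the restriction of $p$ to a face of the cube. By a \emph{face} we mean a product $Q=Q_1\times\dots\times Q_N$ in which each $Q_c$ is $\{0\}$, $\{1\}$ or $I$.

\begin{lemma}\label{l:face}
Suppose that all cuts made in forming $W(p,\chi)$ and $W(p',\chi')$ are $\beta$-short. Assume that $\chi=\chi'$ on $B=B(0,\varrho+N\beta)$, and that $p_\tau=p'_\tau$ for all $\tau$ in a face $Q$ containing $\chi(B)$. Then $W(p,\chi)$ and $W(p',\chi')$ are equivalent on $B(0,\varrho)$.
\end{lemma}

\begin{proof}
Let $w_c$ and $w'_c$ be the $(N-c)$-words obtained after $c$ steps, and put
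\[
X_c=B(0,\varrho+(N-c)\beta)\times Q_{c+1}\times\dots\times Q_N .
\]
We show by induction that $w_c$ and $w'_c$ are equivalent on $X_c$. For $c=0$ this is the hypothesis, and for $c=N$ it is the conclusion. Assume it for $c-1$.

Suppose first that $Q_c=I$. Take two letters occurring in $w_{c-1}$ or $w'_{c-1}$ that agree on $X_{c-1}$. By Lemma \ref{l:cut}(2), their $i$-th cuts agree on $X_c$, whether we cut by $\chi_c$ or by $\chi_c'$. Thus $\sC_i$ induces a well-defined map on the restricted letters that occur, and hence a homomorphism of free groups. It follows that $\sC_iw_{c-1}$ and $\sC_iw'_{c-1}$ are equivalent on $X_c$. The same is true for $\sE_i$, and therefore for the products $w_c$ and $w'_c$.

If $Q_c=\{0\}$, then $\chi_c=\chi'_c=0$ on $B$. By \eqref{e:tel}, the words $w_c$ and $w'_c$ are equivalent on $X_c$ to $\sE_0w_{c-1}$ and $\sE_0w'_{c-1}$, respectively. The last two words are equivalent on $X_c$ by the induction hypothesis. The case $Q_c=\{1\}$ is the same, with $\sE_{m_c}$ in place of $\sE_0$.
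\end{proof}

We now substitute an embedding into these words. A family of data is \emph{compact} if it is compact in the topology of $C^\infty$ convergence on compact sets and all of its functions $\chi$ are supported in one compact set.

\begin{prop}\label{p:mix}
Let $\mathcal F$ be a compact family of data. There are integers $m_1,\dots,m_N$ and constants $R,C_0\ge1$ and $\varepsilon_0>0$ such that the following hold for every embedding $h:B(0,R)\to\He$ with $\|h\|\le\varepsilon_0$ and every $(p,\chi)\in\mathcal F$.
\begin{enumerate}
\item The map $W(p,\chi)(h)$ is an embedding of $B(0,\frac12)$ with displacement at most $C_0\|h\|$. It is $C_0K^{C_0}$-quasiconformal if $h$ is $K$-quasiconformal, and locally $C_0L^{C_0}$-bilipschitz if $h$ is locally $L$-bilipschitz.
\item Let $(p',\chi')\in\mathcal F$. Suppose that $\chi=\chi'$ on $B(0,\frac14)$ and that $p_\tau=p'_\tau$ for all $\tau$ in a face containing $\chi(B(0,\frac14))$. Then
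\[
W(p,\chi)(h)=W(p',\chi')(h)\quad\text{on }B(0,\tfrac1{16}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $\beta=1/(8N)$. The fields $\widetilde V$ in the first step are uniformly bounded and supported in one compact set. So we can choose $m_1$ such that all cuts in this step are $\beta$-short. Solutions of differential equations depend continuously on the equation, so the letters produced in the first step again range over a compact family. We then choose $m_2$ in the same way, and so on. In the end, the letters $q$ of all the words $W(p,\chi)$ lie in a compact family of contactomorphisms.

Choose $R$ so that $q(B(0,2))\subset B(0,R-3)$ for all these $q$. Choose $\Lambda\geq1$ so that $q$ and $q^{-1}$ are $\Lambda$-Lipschitz on $B(0,R)$. This is possible because their horizontal derivatives are uniformly bounded on compact sets. Let $\varepsilon_0=1/(20\ell\Lambda)$.

The homotopy $y\mapsto y\cdot\delta_s(y^{-1}h(y))$, $s\in[0,1]$, joins the identity to $h$ and moves points by at most $\|h\|<1$. By degree theory, the image of $h$ contains $B(0,R-2)$. Hence $(h^{\pm1})^q$ is an embedding of $B(0,1)$ with displacement at most $\Lambda\|h\|$. It is $\Lambda^4K$-quasiconformal, respectively locally $\Lambda^2L$-bilipschitz. A composition of at most $\ell$ such maps moves points by at most $\ell\Lambda\|h\|<\frac1{16}$. This proves (1).

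In (2), the two words are equivalent on $B=B(0,\frac18)$ by Lemma \ref{l:face}. So they can be brought to the same word by replacing letters with letters that agree with them on $B$, and by deleting adjacent pairs $[q]^{e}[q]^{-e}$. Neither move increases the length. Thus, when any of the intermediate words is evaluated at a point of $B(0,\frac1{16})$, all points that occur lie in $B$.

A deletion clearly does not change the value. For a replacement, suppose that $q=q'$ on $B$, and that both $y$ and $y'=(h^{e})^q(y)$ lie in $B$. Then
\[
q'(y')=q(y')=h^{e}(q(y))=h^{e}(q'(y)),
\]
so $y'=(h^{e})^{q'}(y)$. This proves (2).
\end{proof}

\section{The deformation theorem}\label{s:def}

We will prove Theorem \ref{t:def} for one value $r=r_0(n)$, specified below. The general case follows by conjugating with a dilation.

\subsection{A colored Whitney cover}
Put
\[
\Omega=B(A,200),\qquad \rho(x)=\min\big\{1,\ \tfrac1{100}d(x,\He\setminus\Omega)\big\},
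\]
with $\rho=1$ if $\Omega=\He$. The function $\rho$ is $\frac1{100}$-Lipschitz, is positive exactly on $\Omega$, and equals $1$ on $B(A,100)$.

Let $\mathcal Z\subset\Omega$ be a maximal set for which the balls $B(a,\rho(a)/4)$, $a\in\mathcal Z$, are disjoint. For each $x\in\Omega$, maximality gives $a\in\mathcal Z$ with $d(x,a)<(\rho(x)+\rho(a))/4$. The Lipschitz bound on $\rho$ then yields
\begin{equation}\label{e:cover}
B(x,\rho(x)/4)\subset B(a,\rho(a)).
\end{equation}
Fix a smooth function $\zeta:\He\to I$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. For $a\in\mathcal Z$, put $\zeta_a=\zeta\circ\Phi_{a,\rho(a)}^{-1}$.

Call $a\in\mathcal Z$ a \emph{neighbor} of $x\in\Omega$ if $B(a,2\rho(a))$ meets $B(x,\rho(x))$. In that case,
\begin{equation}\label{e:nb}
d(a,x)<4\rho(x),\qquad 0.9\le\rho(a)/\rho(x)\le1.1 .
\end{equation}
If $a$ and $a'$ are neighbors of the same point, then $d(a,a')<9\rho(a)$ and $\rho(a')\ge\rho(a)/2$. By comparison of volumes, the number of such $a'$ for a given $a$ is bounded in terms of $n$. We can therefore color $\mathcal Z$ with $N=N(n)$ colors so that the neighbors of each $x\in\Omega$ have distinct colors.

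\subsection{The local data}
For $a\in\He$ and $s>0$, let
\[
\Delta_{a,s}(y)=a\cdot\delta_{1/s}(a^{-1}y).
\]
The conjugate of $h$ by $\Delta_{a,s}$ is a copy of $h$ rescaled about $a$ by the factor $s$. Our aim is to join the copies with $a\in\mathcal Z$ and $s=\rho(a)$.

We attach a datum $(p^x,\chi^x)$ to each $x\in\Omega$. For a color $c\in\{1,\dots,N\}$, set
\[
(a_c,r_c,\chi^x_c)=
\begin{cases}
(a,\rho(a),\zeta_a)&\text{if $x$ has a neighbor $a$ of color $c$},\\
(x,\rho(x),0)&\text{otherwise}.
\end{cases}
\]
Also set $(a_0,r_0')=(x,\rho(x))$. For $\tau\in I^N$, let $\tau_0=\prod_{c=1}^N(1-\tau_c)$, and form the following convex combination in $\R^{2n+1}\times\R$:
\begin{equation}\label{e:convex}
(a(\tau),r(\tau))=\frac{\tau_0\,(a_0,r_0')+\sum_{c=1}^N\tau_c\,(a_c,r_c)}{\tau_0+\sum_{c=1}^N\tau_c}.
\end{equation}
The denominator is positive on $I^N$. We define $p^x_\tau=\Delta_{a(\tau),r(\tau)}$.

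These data have bounded geometry in the following sense. Fix $x\in\Omega$ and write $\Phi=\Phi_{x,\rho(x)}$ and $\Psi=\Phi_{x,1}^{-1}$. For $x'\in B(x,\rho(x)/100)$, we call
\[
(\Psi\circ p^{x'}\circ\Phi,\ \chi^{x'}\circ\Phi)
\]
the datum of $x'$ \emph{normalized at $x$}.

To compute it, write each pair $(a,r)$ entering \eqref{e:convex} for $x'$ as $(\Phi(b),\rho(x)s)$. By \eqref{e:nb}, we have $b\in\bar B(0,5)$ and $s\in[\frac12,2]$. Since $\Phi$ is affine,
\[
\Psi\circ p^{x'}_\tau\circ\Phi(y)=\delta_{\rho(x)}(b(\tau))\cdot\delta_{1/s(\tau)}\big(b(\tau)^{-1}y\big),
\]
where $(b(\tau),s(\tau))$ is the corresponding convex combination of the pairs $(b,s)$. Each $\chi^{x'}_c\circ\Phi$ is either $0$ or $\zeta\circ\Phi_{b,s}^{-1}$ for one of these pairs.

Let $\mathcal F$ be the family of all data given by these formulas, where the $N+1$ pairs $(b,s)$ range over $\bar B(0,5)\times[\frac12,2]$ and $\rho(x)$ is replaced by any number in $[0,1]$, with $\delta_0(b)=0$. This family is compact, depends only on $n$, and contains all normalized data. Take $m_1,\dots,m_N$, $R$, $C_0$ and $\varepsilon_0$ from Proposition \ref{p:mix} for $\mathcal F$.

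\subsection{Proof of Theorem \ref{t:def}}
Put $r_0=200+R$. Let $h:B(A,r_0)\to\He$ be an embedding with
\[
\|h\|\le\min\{\varepsilon_0,\ 1/(400C_0)\}.
\]
For $x\in\Omega$, the map $h$ is defined on $B(x,R)$. Set
\[
g_x=W(p^x,\chi^x)(h).
\]
By \eqref{e:equiv}, the map $\Phi^{-1}\circ g_{x'}\circ\Phi$ is obtained by substituting $\Psi\circ h\circ\Psi^{-1}$ into the word of the datum of $x'$ normalized at $x$. Since $\Psi$ is an isometry, Proposition \ref{p:mix} applies. In particular, $g_x$ is an embedding of $B(x,\rho(x)/2)$ with displacement at most $C_0\|h\|\rho(x)$, and it satisfies the distortion bounds of Proposition \ref{p:mix}(1).

\emph{The maps $g_x$ are compatible.} Let $x'\in B(x,\rho(x)/100)$, and put $B=B(x,\rho(x)/4)$. The ball $B$ lies in both $B(x,\rho(x))$ and $B(x',\rho(x'))$. So every $a\in\mathcal Z$ for which $\zeta_a$ does not vanish identically on $B$ is a neighbor of both $x$ and $x'$. For each color $c$ there are thus two possibilities.
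\begin{enumerate}
\item[(i)] Both $\chi^x_c$ and $\chi^{x'}_c$ vanish on $B$. We put $Q_c=\{0\}$.
\item[(ii)] Both equal $\zeta_a$ for a common neighbor $a$, and $\zeta_a\not\equiv0$ on $B$. We put $Q_c=\{1\}$ if $\zeta_a=1$ on $B$, and $Q_c=I$ otherwise.
\end{enumerate}
Then $\chi^x=\chi^{x'}$ on $B$, and the face $Q=\prod Q_c$ contains $\chi^x(B)$. By \eqref{e:cover}, at least one $Q_c$ equals $\{1\}$, so $\tau_0=0$ on $Q$. For $\tau\in Q$, only common neighbors of $x$ and $x'$ contribute to \eqref{e:convex}. Hence $p^x_\tau=p^{x'}_\tau$ on $Q$, and Proposition \ref{p:mix}(2) gives $g_x=g_{x'}$ on $B(x,\rho(x)/16)$.

Now define
\[
\hat h(x)=g_x(x)\quad\text{for }x\in\Omega,\qquad \hat h(x)=x\quad\text{for }x\notin\Omega .
\]
We have just shown that
\begin{equation}\label{e:local}
\hat h=g_x\quad\text{on }B(x,\rho(x)/100),\qquad x\in\Omega .
\end{equation}
Moreover, for all $x\in\He$,
\begin{equation}\label{e:move}
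d(\hat h(x),x)\le C_0\|h\|\rho(x)\le\rho(x)/400 .
\end{equation}

\emph{The map $\hat h$ is a homeomorphism.} By \eqref{e:local} and \eqref{e:move}, it is continuous and proper, and it maps $\Omega$ into $\Omega$. Suppose that $\hat h(x)=\hat h(x')$ with $x,x'\in\Omega$ and $\rho(x')\le\rho(x)$. Then $d(x,x')\le\rho(x)/200$ by \eqref{e:move}, so $x=x'$ by \eqref{e:local}. Thus $\hat h$ is injective. Its image is closed by properness and open by invariance of domain, so it is all of $\He$.

\emph{Verification of \textup{(1)--(4)}.} Let $x\in B(A,90)$. Then $\rho=1$ at $x$ and at all its neighbors, so $p^x_\tau=\id$ for all $\tau$. All letters of $W(p^x,\chi^x)$ are then the identity. The exponents add up to $1$, so $\hat h(x)=h(x)$. Together with \eqref{e:move}, this proves (1). If $x\in\Omega$ and $h$ is the identity on $B(x,R)$, then $g_x$ is the identity, which proves (2).

On $\Omega$, the bounds in (3) follow from \eqref{e:local}. For $x\notin\Omega$ and any $y\in\He$, \eqref{e:move} gives $d(\hat h(y),y)\le\frac12d(x,y)$, and hence
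\[
\tfrac12d(x,y)\le d(\hat h(x),\hat h(y))\le\tfrac32d(x,y).
\]
Lemma \ref{l:rbl} now gives (3).

Finally, near each point of $\Omega$, the map $\hat h$ is a fixed word in $h$ and $h^{-1}$, and so depends continuously on $h$. Near the complement of $\Omega$, it is close to the identity uniformly in $h$, by \eqref{e:move}. This proves (4). \qed

\begin{remark}\label{r:eucl}
Sections \ref{s:words} and \ref{s:def} apply without change to $\R^m$ if contactomorphisms are replaced by diffeomorphisms and $\widetilde V$ is replaced by $\chi V$. So Theorem \ref{t:def} also holds in $\R^m$. This reproves the deformation theorem of \cite{Su,TV} for open subsets of $\R^m$ without using hyperbolic manifolds.
\end{remark}

\section{The annulus theorem}\label{s:annulus}

Throughout this section, if the given mapping is locally bilipschitz, then so is every mapping that we construct from it. This yields the bilipschitz statements.

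\subsection{Proof of Theorem \ref{t:balls}}
Let $U$ be the domain of $f$, and let $x_i\in\inte E_i$ be a point at which $f$ is positive.

We first extend the germs of $f$ at these points. Choose disjoint Darboux charts centered at the $x_i$. By Lemma \ref{l:smooth}(1) and (2), there is a compactly supported contactomorphism $\psi$ such that $h=\psi^{-1}\circ f$ fixes each $x_i$ and has the identity as its Pansu differential there. In the $i$-th chart, this means that
\[
d(h(y),y)=o(d(y,0))\quad\text{as }y\to0 .
\]
For small $r$, Theorem \ref{t:def} therefore applies to $h$ on $B(0,r)$, with $A=\{0\}$. It gives a quasiconformal homeomorphism $\hat h_i$, compactly supported in the chart, that agrees with $h$ near $x_i$. Extend it to $M$ by the identity. Then $F_0=\psi\circ\hat h_1\circ\dots\circ\hat h_k$ agrees with $f$ on a neighborhood $O\subset U$ of $\{x_1,\dots,x_k\}$.

We pass from the points to the balls as in the classical disc theorem. By Lemma \ref{l:smooth}(3), there is a contactomorphism $\sigma$, compactly supported in $U$, with $\sigma(\bigcup E_i)\subset O$. Let $\sigma'=f\circ\sigma\circ f^{-1}$ on $f(U)$, and $\sigma'=\id$ elsewhere. This is a compactly supported quasiconformal homeomorphism of $M$, and so is
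\[
F=(\sigma')^{-1}\circ F_0\circ\sigma .
\]
On the neighborhood $\sigma^{-1}(O)$ of $\bigcup E_i$, we have $F=f\circ\sigma^{-1}\circ f^{-1}\circ f\circ\sigma=f$. \qed

\subsection{Control of the dilatation}
The proof above gives no bound on $K(F)$, because it depends on how fast $f$ approaches its differential. A second application of Theorem \ref{t:def} provides one. The normalization in the next statement can always be achieved by composing with a similarity.

\begin{thm}\label{t:quant}
For all $K\ge1$ and $a>1$ there is $K^*=K^*(n,K,a)$ with the following property. Let $f:\inte D_a\to\He$ be a positive $K$-quasiconformal embedding with $f(0)=0$ and $\max_{D_1}|f|=1$. Then there is a $K^*$-quasiconformal homeomorphism of $\He$ that equals $f$ on $D_1$ and the identity outside $D_a$.
\end{thm}

\begin{proof}
Suppose not. Then there are such embeddings $f_j$ for which no extension as in the statement is $j$-quasiconformal. By (Q2), we may assume that the $f_j$ converge locally uniformly to an embedding $f$. Since $f(D_1)\subset D_1$, we can choose $1<b<b'<a$ with $f(D_{b'})\subset\inte D_a$. Choose $r>0$ with $B(D_1,r)\subset D_b$.

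Fix $i$ so large that $f_i(D_{b'})\subset\inte D_a$ and that, for all $j\ge i$, the map $h_j=f_i^{-1}\circ f_j$ takes $D_b$ into $D_{b'}$ with displacement at most $\varepsilon r$. Theorem \ref{t:balls}, applied in $M=\inte D_a$, gives a quasiconformal homeomorphism $F$ that is supported in $D_a$ and equals $f_i$ on $D_{b'}$. Let $\hat h_j$ be given by Theorem \ref{t:def} with $A=D_1$. Then $F\circ\hat h_j$ equals $f_j$ on $D_1$ and the identity outside $D_a$. Its dilatation is at most $K(F)\,CK^{2C}$, which does not depend on $j$. This is a contradiction.
\end{proof}

\subsection{Filling in a sphere}
The next lemma follows Mazur's argument \cite{Mz}. Vertical translations supply the infinite repetition, and a contact flow supplies the shift.

\begin{lemma}\label{l:sch}
Let $E\subset\Sp$ be a round ball, and let $f$ be a quasiconformal embedding of a neighborhood of $\partial E$ into $\Sp$. Then some quasiconformal embedding of a neighborhood of $E$ agrees with $f$ near $\partial E$.
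\end{lemma}

\begin{proof}
Let $E_1=\Sp\setminus\inte E$. Choose a round ball $E_2\subset\inte E$ so large that the closed shell $Z=\Sp\setminus\inte(E_1\cup E_2)$ lies in the domain of $f$. We have to extend the germ of $f$ along $\partial E_1$ over $\Sp\setminus E_1$. This problem is unchanged if we compose $f$ on either side with quasiconformal homeomorphisms of $\Sp$ and move the $E_i$ accordingly.

\emph{Normalization.} Pick a point $q\in\inte Z$ at which $f$ or $\kappa\circ f$ is positive. By Theorem \ref{t:balls}, $f$ agrees near $q$ with a quasiconformal homeomorphism of $\Sp$. So we may assume that $f$ is the identity near $q$, and that $q=\infty$. Then $E_1$ and $E_2$ are disjoint standard balls in $\He$. After shrinking them by Lemma \ref{l:smooth}(3), we may also assume that their projections to $\C^n$ are disjoint.

By the Jordan--Brouwer theorem, $\Sp\setminus f(Z)$ has two components. Let $Y_i\subset\He$ be the closure of the one bounded by $f(\partial E_i)$. Choose $b$ so large that $\inte D_b$ contains the $E_i$ and the $Y_i$, and that $f$ is the identity near $\Sp\setminus\inte D_b$. Put $T(z,t)=(z,t+3b^2)$. The balls $T^j(D_b)$, $j\in\mathbb Z$, are disjoint.

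\emph{Repetition.} Let
\[
Z_\infty=\He\setminus\bigcup_{j\ge0}T^j(\inte E_1\cup\inte E_2).
\]
Define $F=T^j\circ f\circ T^{-j}$ in $T^j(D_b)$ for $j\ge0$, and $F=\id$ elsewhere. This is a quasiconformal embedding of a neighborhood of $Z_\infty$. The complement of $F(Z_\infty)$ in $\He$ is the union of the interiors of the sets $T^j(Y_i)$, $j\ge0$.

\emph{Shift.} Choose $P\in C_c^\infty(\C^n)$ equal to $3b^2$ near the projection of $E_1$ and to $0$ near the projection of $E_2$. Let $\Theta$ be the time-one map of the contact vector field with potential $(z,t)\mapsto P(z)$. For every $j\in\mathbb Z$, it equals $T$ near $T^j(E_1)$ and the identity near $T^j(E_2)$. It commutes with vertical translations and is the identity outside a vertical cylinder, so it is bilipschitz and has bounded displacement. It maps $Z_\infty\setminus T^{-1}(\inte E_1)$ onto $Z_\infty$.

Since $F$ is the identity on $T^{-1}(D_b)$, the composition $G=F\circ\Theta\circ F^{-1}$ maps $F(Z_\infty)\setminus T^{-1}(\inte E_1)$ onto $F(Z_\infty)$. For $j\ge0$, the definitions give
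\[
G=T\ \text{ near }T^j(\partial Y_1),\qquad
G=\id\ \text{ near }T^j(\partial Y_2),\qquad
G=f\circ T\ \text{ near }T^{-1}(\partial E_1).
\]
Extend $G$ by $T$ on each $T^j(Y_1)$ and by the identity on each $T^j(Y_2)$, for $j\ge0$. Then $G\circ T^{-1}$ is a homeomorphism from $\He\setminus\inte E_1$ onto $\He\setminus\inte Y_1$. It agrees with $f$ near $\partial E_1$, so it extends across $\partial E_1$. Its dilatation is at most $K(f)^2K(\Theta)$.

It remains to treat the point at infinity. The map $G\circ T^{-1}$ has bounded displacement, so $|G(T^{-1}x)|/|x|\to1$ as $x\to\infty$. After conjugating by the inversion $\iota$, Lemma \ref{l:rbl} shows that it extends quasiconformally to $\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:annulus}}
By Lemma \ref{l:sch}, there is a quasiconformal embedding $G_i$ of a neighborhood of $E_i$ that agrees with $f$ near $\partial E_i$. The set $G_i(\inte E_i)$ is a component of $\Sp\setminus f(\partial E_i)$, and so it equals $X_i$. The sets $G_i(E_i)=\bar X_i$ are disjoint. Hence the $G_i$ together define an embedding of a neighborhood of $\bigcup E_i$. It is positive at almost every point near $\bigcup\partial E_i$, and in particular at an interior point of each $E_i$. Theorem \ref{t:balls} completes the proof. \qed

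\begin{remark}
Positivity concerns only the parametrization of the spheres. If $f$ is not assumed positive, we can precompose each $G_i$, where necessary, with a conformal self-map of $E_i$ that reverses the coorientation. So there is always a quasiconformal homeomorphism of $\Sp$ that takes each $E_i$ onto $\bar X_i$.
\end{remark}

\section{UQR mappings on spheres and lens spaces}\label{s:uqr}

Following \cite{FLP}, a non-constant mapping $f$ is \emph{$K$-quasiregular} if it is continuous, open, discrete and sense-preserving, $H(\cdot,f)$ is locally bounded and at most $K$ almost everywhere, and both the branch set $B_f$ and its image are null sets. The last condition is now known to be automatic \cite{GNWX}.

On contact manifolds, this definition is equivalent to the analytic one \cite{GW}. In particular, non-constant quasiregular mappings are closed under composition and pull back null sets to null sets; see also \cite{Da}. Away from $B_f$, the mapping $f$ is locally quasiconformal, so (Q1) gives $K(f\circ g)\le K(f)K(g)$.

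\subsection{Proof of Theorem \ref{t:uqr}}
We build a conformal trap, as in \cite{IM,Ma,MP}. Let $k\ge2$ be the degree of $f$. The set $f(B_f)$ is compact and null, and over its complement $f$ is a $k$-sheeted covering. After conjugating by a conformal transformation, we may assume that $0,\infty\notin f(B_f)$ and that a neighborhood of $D_1$ is evenly covered. Let $f_1,\dots,f_k$ be the branches of $f^{-1}$ on this neighborhood. Choose $R>1$ so large that $f^{-1}$ has a branch $f_0$ near $\Sp\setminus\inte D_R$.

Choose $s<1$ and points $a_1,\dots,a_k$ such that the balls $E_i=a_i\cdot D_s$ are disjoint and lie in $\inte D_1$. Put $E_0=\Sp\setminus\inte D_1$, and define
\[
\mu_0=\delta_R,\qquad \mu_i=\Phi_{a_i,s}^{-1}\quad(1\le i\le k).
\]
Thus $\mu_0(E_0)=\Sp\setminus\inte D_R$, and $\mu_i(E_i)=D_1$ for $i\ge1$. Replacing $\mu_i$ by $\kappa\circ\mu_i$ where necessary, we may assume that $f_i\circ\mu_i$ is positive at some interior point of $E_i$, for $0\le i\le k$.

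The sets $f_i(\mu_i(E_i))$ are disjoint. By Theorem \ref{t:balls}, there is a quasiconformal homeomorphism $\varphi$ of $\Sp$ that equals $f_i\circ\mu_i$ near $E_i$ for each $i$. It is sense-preserving, since it is positive at some point. The quasiregular mapping $g=f\circ\varphi$ satisfies
\[
g=\mu_i\ \text{ near }E_i\quad(0\le i\le k),\qquad g^{-1}(D_1)=E_1\cup\dots\cup E_k .
\]
There are three possibilities for a point $x\in\Sp$.
\begin{enumerate}
\item If $x\in E_0$, then $g$ is conformal near $x$ and $g(x)\in E_0$.
\item If $x\in E_i$ for some $i\ge1$, then $g$ is conformal near $x$.
\item Otherwise $g(x)\notin D_1$, so $g(x)\in E_0$.
\end{enumerate}
An orbit therefore contains at most one point near which $g$ is not conformal. Hence $K(g^m)\le K(g)$ for all $m$, and $g$ is UQR.

Let $J=\bigcap_m g^{-m}(D_1)$. This is the attractor of the contractions $\mu_1^{-1},\dots,\mu_k^{-1}$ of $D_1$. Their images are disjoint, so $J$ is a Cantor set. The orbit of a point outside $J$ enters $\Sp\setminus D_1$, so the iterates converge to $\infty$ locally uniformly on the dense open set $\Sp\setminus J$. The orbits of points of $J$ stay in $D_1$. It follows that $J$ is the Julia set of $g$.

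Finally, $\varphi\circ f=\varphi\circ g\circ\varphi^{-1}$ is UQR with Julia set $\varphi(J)$, and its branch set is $B_f$. \qed

\begin{remark}
By \cite[\S6]{FLP}, the mapping $g$ preserves a bounded measurable conformal structure on the horizontal bundle. So $f=g\circ\varphi^{-1}$ is a Sto\"ilow factorization in the sense of \cite{MP}: a quasiconformal homeomorphism followed by a mapping that is rational for a suitable conformal structure.
\end{remark}

\subsection{Quotients of the sphere}
Applied to the multi-twist maps, the following corollary recovers the existence of branched UQR mappings on lens spaces from \cite{FLP}.

\begin{cor}\label{c:lens}
Let $M$ be a closed contact sub-Riemannian manifold, and let $\pi:\Sp\to M$ and $f:M\to\Sp$ be non-constant quasiregular mappings, not both injective. Then there is a quasiconformal homeomorphism $\varphi$ of $\Sp$ such that $\pi\circ\varphi\circ f$ is UQR. In particular, every non-constant quasiregular mapping from a lens space to $\Sp$ has the same branch set as some UQR self-mapping of that lens space.
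\end{cor}

\begin{proof}
Choose $\varphi$ by Theorem \ref{t:uqr} so that $g=\varphi\circ f\circ\pi$ is UQR. The iterates
\[
(\pi\circ\varphi\circ f)^m=\pi\circ g^{m-1}\circ\varphi\circ f
\]
then have uniformly bounded dilatation. For a lens space, take $\pi$ to be the covering projection, which does not branch.
\end{proof}

\section{Groups of quasiconformal mappings}\label{s:group}

\subsection{Local contractibility}
\begin{proof}[Proof of Theorem \ref{t:group}(1)]
Choose Darboux charts $\theta_j:B(0,5)\to M$, $1\le j\le k$, such that the sets $\theta_j(B(0,1))$ cover $M$. Fix a small $r\in(0,1)$. For $h$ sufficiently close to the identity, define $h_0=h$ and $h_j=g_j^{-1}\circ h_{j-1}$. Here $g_j$ is obtained by applying Theorem \ref{t:def} to $h_{j-1}$ in the $j$-th chart, with $A=\bar B(0,2)$, and extending by the identity.

The map $h_j$ is the identity on $\theta_j(B(0,2))$. By Theorem \ref{t:def}(2), each later step removes from this set only points within distance $O(r)$ of its complement. If $r$ is small enough, it follows that $h_k=\id$, that is,
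\[
h=g_1\circ\dots\circ g_k .
\]
Each $g_j$ is supported in $\theta_j(\bar B(0,3))$, depends continuously on $h$, and is the identity when $h$ is. In the $j$-th chart, replace $g_j$ by $\delta_s\circ g_j\circ\delta_s^{-1}$ and let $s$ decrease from $1$ to $0$. This contracts a neighborhood of the identity within the group, keeping the identity fixed.
\end{proof}

\subsection{Simplicity}
The quasi-isometry group of complex hyperbolic $(n+1)$-space is identified with the quasiconformal group of $\Sp$ by passing to boundary values \cite{Pa,Pau,HK}. For the latter group we use Anderson's argument \cite{An}.

\begin{proof}[Proof of Theorem \ref{t:group}(2)]
Let $\mathcal G$ be the normal subgroup generated by the quasiconformal homeomorphisms that are the identity on some nonempty open set. Suppose that $f$ is positive at a point. Apply Theorem \ref{t:balls} to a small ball about this point, in the complement of a suitable point of $\Sp$. This gives $F\in\mathcal G$ such that $F^{-1}\circ f$ is the identity on the ball. Hence $f\in\mathcal G$. For any $f$, one of $f$ and $\kappa\circ f$ is positive somewhere, so $\mathcal G$ has index at most two.

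Let $\mathcal N$ be a nontrivial normal subgroup of $\mathcal G$. Choose $u\in\mathcal N$ and a nonempty open set $O$ with $u(O)\cap O=\emptyset$. After a conformal change of coordinates, we may assume that $D_4\subset O$. If $v$ and $w$ are compactly supported in $O$, then
\[
[v,w]=[[v,u],w]\in\mathcal N .
\]

Every generator of $\mathcal G$ is supported in a round ball. So it is conjugate, by a positive conformal transformation, to a map $c$ supported in $\inte D_2\setminus D_1$. Let $w$ be a contactomorphism, compactly supported in $O$, that equals $\delta_{1/2}$ on $D_2$. Put
\[
v=\prod_{j\ge0}w^j\circ c\circ w^{-j}.
\]
The factors are rescaled copies of $c$ with disjoint supports that accumulate only at $0$, so $v$ is quasiconformal by Lemma \ref{l:rbl}. Since $c=[v,w]\in\mathcal N$, we conclude that $\mathcal N=\mathcal G$.
\end{proof}

For even $n$ the map $\kappa$ reverses orientation, so the index is exactly two. For odd $n$ it preserves orientation, and our argument does not decide the following.

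\begin{question}
For odd $n$, does $\kappa$ belong to $\mathcal G$? Can the positivity assumption in Theorem \ref{t:annulus} be dropped in these dimensions?
\end{question}

\begin{thebibliography}{GNWX}

\bibitem[An]{An} R.~D. Anderson, \emph{The algebraic simplicity of certain groups of homeomorphisms}, Amer. J. Math. 80 (1958), 955--963.

\bibitem[BFP]{BFP} Z.~M. Balogh, K. F\"assler and K. Peltonen, \emph{Uniformly quasiregular maps on the compactified Heisenberg group}, J. Geom. Anal. 22 (2012), 633--665.

\bibitem[\v Ce]{Ce} A.~V. \v Cernavski\u\i, \emph{Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sb. 79 (1969), 307--356.

\bibitem[Da]{Da} N.~S. Dairbekov, \emph{Mappings with bounded distortion on Heisenberg groups}, Siberian Math. J. 41 (2000), 465--486.

\bibitem[EK]{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

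\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem[FLP]{FLP} K. F\"assler, A. Lukyanenko and K. Peltonen, \emph{Quasiregular mappings on sub-Riemannian manifolds}, J. Geom. Anal. 26 (2016), 1754--1794; arXiv:1312.0271.

\bibitem[Ge]{Ge} F.~W. Gehring, \emph{Extension theorems for quasiconformal mappings in $n$-space}, J. Analyse Math. 19 (1967), 149--169.

\bibitem[Gei]{Gei} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem[Gi]{Gi} J. Giblin, \emph{Simplicity of $QC(S^n)$ and $LIP(S^n)$}, arXiv:math/0506599.

\bibitem[GNWX]{GNWX} C.-Y. Guo, S. Nicolussi Golo, M. Williams and Y. Xuan, \emph{Quasiregular mappings between equiregular subRiemannian manifolds}, arXiv:1505.00891.

\bibitem[GW]{GW} C.-Y. Guo and M. Williams, \emph{Geometric function theory: the art of pullback factorization}, arXiv:1611.02478.

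\bibitem[HK]{HK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998), 1--61.

\bibitem[IM]{IM} T. Iwaniec and G. Martin, \emph{Quasiregular semigroups}, Ann. Acad. Sci. Fenn. Math. 21 (1996), 241--254.

\bibitem[KR]{KR} A. Kor\'anyi and H.~M. Reimann, \emph{Foundations for the theory of quasiconformal mappings on the Heisenberg group}, Adv. Math. 111 (1995), 1--87.

\bibitem[MM]{MM} G.~A. Margulis and G.~D. Mostow, \emph{The differential of a quasi-conformal mapping of a Carnot--Carath\'eodory space}, Geom. Funct. Anal. 5 (1995), 402--433.

\bibitem[Ma]{Ma} G.~J. Martin, \emph{Branch sets of uniformly quasiregular maps}, Conform. Geom. Dyn. 1 (1997), 24--27.

\bibitem[MP]{MP} G.~J. Martin and K. Peltonen, \emph{Sto\"ilow factorization for quasiregular mappings in all dimensions}, Proc. Amer. Math. Soc. 138 (2010), 147--151.

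\bibitem[Mz]{Mz} B. Mazur, \emph{On embeddings of spheres}, Bull. Amer. Math. Soc. 65 (1959), 59--65.

\bibitem[Pa]{Pa} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989), 1--60.

\bibitem[Pau]{Pau} F. Paulin, \emph{Un groupe hyperbolique est d\'etermin\'e par son bord}, J. London Math. Soc. 54 (1996), 50--74.

\bibitem[Si]{Si} L.~C. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972), 123--163.

\bibitem[Su]{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in: Geometric topology (Athens, Ga., 1977), Academic Press, 1979, 543--555.

\bibitem[TV]{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz approximation and quasiconformal extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981), 303--342.

\end{thebibliography}

\end{document}
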